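\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\muhat}{\widehat{\mu}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title[A polynomial relative Bogomolov bound]{A Polynomial Bound in the Relative Bogomolov Conjecture for Fibered Products of Elliptic Curves}
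\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K\"uhne proved the relative Bogomolov conjecture for fibered products of families of elliptic curves, with an unspecified height gap. We show that the gap is at least a fixed negative power of the degree of the subvariety. The bound depends neither on the family, nor on the height of the subvariety, nor on its field of definition. For curves, we also bound the number of small points, and hence of torsion points, by a fixed power of the degree.
\end{abstract}

\maketitle

Let $A\to S$ be a family of $g$-dimensional abelian varieties over $\IQbar$, and let $X\subset A$ be an irreducible subvariety that dominates $S$ and lies in no proper horizontal torsion coset. The relative Bogomolov conjecture \cite[Conjecture 1.2]{DGH}, which goes back to Zhang \cite{Zhang}, predicts the following: if $\dim X<g$, then the points of $X$ of N\'eron-Tate height less than some $\varepsilon(X)>0$ are not Zariski-dense. K\"uhne \cite[Theorem 1]{Kuehne} proved this for fibered products of families of elliptic curves, after DeMarco and Mavraki \cite{DM} had treated curves in such products. Nguyen-Dang \cite{ND} has extended K\"uhne's theorem to toric extensions. The statement for torsion points is due to Masser and Zannier \cite{MZ} for curves in these products, and to Gao and Habegger \cite{GH} in general.

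These results do not estimate $\varepsilon(X)$. In a single abelian variety, David and Philippon \cite{DP} proved a lower bound that is polynomial in the degree of $X$ and in the height of the ambient variety. For curves moving in an algebraic family there are uniform, but inexplicit, results such as those of DeMarco, Krieger, and Ye \cite{DKY} and of Mavraki and Schmidt \cite{MS}. In this article, we prove a bound in K\"uhne's setting that is both uniform and polynomial.

After a generically finite base change, every family of elliptic curves is a pullback of the Legendre family
\[
\cE:\ y^2=x(x-1)(x-\lambda),\qquad \lambda\neq0,1,\infty .
\]
It is therefore enough to study subvarieties of the $2g$-dimensional variety $\cE^g\subset(\IP^2\times\IP^1)^g$. Degrees and Weil heights refer to the Segre embedding. We write $\hhat$ for the sum of the N\'eron-Tate heights of the $g$ coordinates. The best possible $\varepsilon(X)$ is the essential minimum
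\[
\muhat(X)=\sup\bigl\{\varepsilon \bigm| \{x\in X(\IQbar)\mid\hhat(x)<\varepsilon\}\text{ is not Zariski-dense in }X\bigr\}.
\]

Over an irreducible subvariety $X\subseteq\cE^g$ we have elliptic schemes $E_1,\dots,E_g$ and a tautological section $\sigma=(\sigma_1,\dots,\sigma_g)$ of their product $A$. We call a section of an elliptic scheme \emph{flat} if it is torsion or becomes a constant section of a constant family on a finite cover. We call $X$ \emph{transverse} if no non-zero homomorphism from $A$ to an elliptic scheme, defined over a generically finite cover of $X$, sends $\sigma$ to a flat section.

\begin{theorem}\label{thm:main}
For each $g$, there exists $\kappa(g)>0$ such that every transverse subvariety $X\subset\cE^g$ over $\IQbar$ with $\dim X<g$ satisfies
\[
\muhat(X)\geq(2\deg X)^{-\kappa(g)}.
\]
\end{theorem}

\begin{theorem}\label{thm:count}
There is an absolute constant $\kappa$ with the following property. If $X\subset\cE^2$ is a transverse curve over $\IQbar$ and $D=2\deg X$, then at most $D^{\kappa}$ points $x\in X(\IQbar)$ satisfy $\hhat(x)\leq D^{-\kappa}\max\{1,h(X)\}$.
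\end{theorem}

Theorem \ref{thm:main} contains K\"uhne's theorem, which we do not use. Indeed, if $X$ lies in no proper horizontal torsion coset and is not transverse, then a quotient of $\sigma$ is a constant non-torsion point, and $\muhat(X)>0$ trivially. The curves $\{P\}\times E\subset E\times E$ show that there is no bound in terms of the degree in that case. Preimages under multiplication by $n$ show that a negative power of the degree is the correct shape of the bound. Theorem \ref{thm:count} bounds the number of torsion points in the theorem of Masser and Zannier, over $\IQbar$, by a fixed power of the degree.

We have not computed the exponents, and our method does not give the optimal ones. It also needs the product structure, so it does not prove the conjecture for general abelian schemes. The proofs occupy Sections \ref{sec:setup} to \ref{sec:last}, and Section \ref{sec:overview} gives an outline.

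\textbf{Notation and conventions.}
\textit{Sizes.} Throughout, $D\geq2$ is an upper bound for the degree of the variety under discussion, and $h\geq1$ is one for its height. Implied constants, and the positive constants $c$, depend at most on $g$. A quantity is \emph{bounded} if it is at most $D^{O(1)}$. A rational function has \emph{bounded complexity} if it is a quotient of polynomials of bounded degree and of height at most $D^{O(1)}h$. We use the geometric and arithmetic B\'ezout theorems \cite{BGS} without comment.

\textit{Places.} All objects are defined over a number field $K$, which we enlarge freely. We set $n_v=[K_v:\IQ_v]/[K:\IQ]$ and write $\cO$ for the valuation ring of $\IC_v$. The symbol $O_v(1)$ denotes an absolutely bounded quantity that vanishes unless $v\mid2\infty$. The distance from $\beta$ to $\IZ$ is $\|\beta\|$.

\textit{Betti maps.} The rank of a Betti map means half of its real rank. By Manin's theorem of the kernel, a section is flat if and only if its Betti coordinates are locally constant. By Andr\'e \cite[Theorems 1 and 3]{Andre}, $X$ is transverse if and only if the Zariski closure of the affine monodromy group of the Betti coordinates of $\sigma$ contains all translations.

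\textit{Skeleta.} At a finite place, a hyperbolic curve of bounded genus with boundedly many marked points has a minimal skeleton with boundedly many vertices and edges. The edges correspond to annuli or punctured discs. The complement of the skeleton consists of the maximal open discs without marked points \cite{BPR}.

\section{Setting up the proofs}\label{sec:setup}

Let $G_v$ be the N\'eron functions of an elliptic curve, normalized so that $\hhat=\sum n_vG_v$. They define a nef adelic line bundle on $\cE$ in the sense of Yuan and Zhang \cite[Theorem 6.1.1]{YZ}. Let $\Lbar_k$ be its pullback from the $k$-th factor and $\Lbar=\sum\Lbar_k$. For an irreducible $V\subseteq\cE^g$ of dimension $d$, we set
\[
H(V)=\Lbar^{d+1}\cdot V .
\]
For a point, this is $\hhat$. Since $G_v=\frac12\log^+|x|_v+O(\log^+|j|_v)+O_v(1)$, all intersection numbers on $V$ of the $\Lbar_k$ and of $\overline{\cO}(1)$ are $O(h(V)+\deg V)$. If $L^d\cdot V>0$, which holds when the Betti map has generic rank $d$, then \cite[Theorem 5.3.3]{YZ} gives
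\begin{equation}\label{eq:fund}
\frac{H(V)}{(d+1)\,L^d\cdot V}\leq\muhat(V)\leq\frac{H(V)}{L^d\cdot V}.
\end{equation}
We also use the inequality of Elkies and Hindry--Silverman \cite{HS1,HS2}. If $P$ is not torsion of order at most $M$, then
\begin{equation}\label{eq:HS}
\sum_{m=1}^M\Bigl(1-\frac m{M+1}\Bigr)G_v(mP)\geq-c\log^+|j|_v-c\,\delta_v\log2M,
\end{equation}
where $\delta_v=1$ for $v\mid\infty$ and $\delta_v=0$ otherwise.

\begin{lemma}\label{lem:slice}
Let $W$ be a component of codimension one of $\{n\sigma_k=0\}\subset V$, where $n\leq D$. If $H(W)\geq\gamma h$ with $0<\gamma\leq1$, then $H(V)\geq(\gamma/D)^{O(1)}h$.
\end{lemma}

\begin{proof}
Pull back the zero section, with its N\'eron functions, by $mn\sigma_k$, and sum with the weights in \eqref{eq:HS}. This adelic divisor contains $W$ with multiplicity at least $M/2$. It becomes effective when $c\log^+|j_k|_v+c\,\delta_v\log 2M$ is added to its Green functions. Intersecting with the nef class $\Lbar^{d}$ gives
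\[
\tfrac M2H(W)\leq M^3n^2H(V)+O(h+D\log2M).
\]
Take for $M$ a large power of $D/\gamma$.
\end{proof}

\begin{lemma}\label{lem:values}
Suppose that $\sigma_k$ is not flat on $V$. For all but boundedly many primes $\ell$, the section $\sigma_k$ has order $\ell$ at some point of $V$. If $V$ is a curve, then $L_k\cdot V\geq D^{-O(1)}$.
\end{lemma}

\begin{proof}
After cutting by general hyperplanes, $V$ is a curve. If $\lambda_k$ is constant, both claims are clear. Otherwise, the function field has a place of multiplicative reduction, at which a bounded multiple $n\sigma_k$ meets the identity component. There $G_v(mn\sigma_k)\geq1/12$ for all $m$. Using \eqref{eq:HS} at the other places, we get $M^3n^2\,L_k\cdot V\geq M/24-O(D)$, whence the lower bound.

In the N\'eron model, $\ell\sigma_k$ meets the zero section $\ell^2L_k\cdot V+O(D)$ times, and the zeros of $\sigma_k$ account for $O(D)$ of these. So all but boundedly many primes occur as orders. Each of the $O(D)$ points at infinity accounts for at most one of them.
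\end{proof}

\begin{lemma}\label{lem:interpol}
For a suitable $c$, the points $x\in V(\IQbar)$ with $h(x)\leq D^{-c}h(V)-1$ lie on a hypersurface of degree $D$ that does not contain $V$.
\end{lemma}

\begin{proof}
Suppose that all forms of degree $D$ vanishing at the points of height at most $h'$ vanish on $V$. These forms cut out the closure of $V$, and by Cramer's rule they have a basis of height at most $D^{O(1)}(h'+1)$. Hence $h(V)\leq D^{O(1)}(h'+1)$.
\end{proof}

The core of the article is the following statement on curves.

\begin{proposition}\label{prop:curve}
A transverse curve $X\subset\cE^2$ of degree at most $D$ satisfies $H(X)\geq D^{-O(1)}\max\{1,h(X)\}$.
\end{proposition}

For its proof, we set $h=\max\{1,h(X)\}$ and assume that $H(X)\leq D^{-\kappa}h$, where $\kappa$ is chosen after all other constants. Let $C$ be the smooth projective curve with function field $\IQbar(X)(\sqrt{\lambda_1},\sqrt{\lambda_2})$. A \emph{torsion value of order $n$} is a point $s\in C$ above $X$ at which $\sigma_1$ has order $n$. By B\'ezout and Lemma \ref{lem:slice}, torsion values of bounded order satisfy
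\begin{equation}\label{eq:small}
h(s)\leq D^{O(1)}h,\qquad\hhat(\sigma_2(s))\leq D^{O(1)-c\kappa}h .
\end{equation}

\section{Overview of the proof}\label{sec:overview}

By \eqref{eq:small}, the points $\sigma_2(s)$ are very small. Lehmer-type bounds would force them to be torsion, but only at the price of a dependence on $[K:\IQ]$. We use instead that torsion values come in clusters, within which the points $\sigma_2(s)$ are congruent. Two congruent small points are both torsion or are related by an isogeny, whatever their degree (Section \ref{sec:gap}). Hence two solutions of Picard--Fuchs equations have many common zeros, and a Wronskian (Section \ref{sec:wronskian}) is too small at too many places.

If $h$ is bounded, the clusters are formed by $p$-torsion in a $p$-adic disc (Section \ref{sec:smallh}). If $h$ is large, they lie on annuli at places of degenerate reduction (Section \ref{sec:largeh}). In Sections \ref{sec:reductions} and \ref{sec:last}, we cut a general $X$ down to a transverse curve by torsion conditions and return to $X$ with Lemma \ref{lem:slice}.

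Some of these ideas have precedents. The case distinction according to the height is familiar from \cite{DKY}. Stoll \cite{Stoll} studied simultaneous torsion in the Legendre family $2$-adically. Binyamini and Daw \cite{BD} bounded degrees of atypical loci by multiplicity estimates, as we do in Lemma \ref{lem:Z}. Andr\'e's theorem and Gao's Ax--Schanuel theorem also enter in \cite{Kuehne}.

\section{Congruent points of small height}\label{sec:gap}

Each of the pairs $(\lambda,x)$, $(1-\lambda,1-x)$, $(1/\lambda,x/\lambda)$ gives a Legendre model of the same curve. When working at a place $v$, we use a pair with $|\lambda|$ minimal and call it \emph{adapted}. If $|j|>1$, and $|j|$ is large in case $v\mid2\infty$, we write the curve as $\IC_v^\times/q^{\IZ}$. For a point with parameter $u$, we set
\[
Q=-\log|q|,\qquad Z=-\log|u|,\qquad\beta=Z/Q .
\]
In adapted coordinates, $-\log|\lambda|=Q/2+O_v(1)$ and
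\begin{equation}\label{eq:xi}
\xi:=\log\max\{1,|x|\}-\log\max\{|\lambda|,|x|\}=\|\beta\|Q+O_v(1).
\end{equation}
With the periodic Bernoulli polynomial $\mathbf B_2$, we also have
\begin{equation}\label{eq:B2}
G_v\geq\tfrac12\mathbf B_2(\beta)Q+O_v(1).
\end{equation}
This is an equality if $\|\beta\|\geq1/20$.

Let $P\in E$ and $P'\in E'$ be points on Legendre curves, $\eta>0$, and $N\geq1$. We call them \emph{$\eta$-congruent at $v$} if one of the following holds.
\begin{enumerate}
\item[(a)] We have $v\nmid2\infty$, and an analytic map from the open unit disc to $\cE$ sends $0$ to $P$ and some $t$ with $|t|\leq e^{-\eta}$ to $P'$.
\item[(b)] We have $Q\geq c_0\eta$ for a large absolute constant $c_0$, and $|Z|\leq Q$. Moreover $(Q,Z)=(Q',Z')$, up to an error of at most $1/N$ if $v\mid\infty$. If $v\mid2\infty$, we require $\eta\geq N$.
\end{enumerate}
In case (a), there are two possibilities. If the reduction is good, then $(E,P)$ and $(E',P')$ coincide modulo the elements of absolute value at most $e^{-\eta}$. Otherwise, $q$ and $u$ are nowhere vanishing functions on the disc, so that $|q'/q-1|$ and $|u'/u-1|$ are at most $e^{-\eta}$.

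We say that an isogeny $\phi:E\to E'$ \emph{agrees with $a\in\IZ$ at $v$} if it reduces to $[a]$ over the residue field (good reduction) or is induced by $u\mapsto u^a$ (all other cases).

\begin{lemma}\label{lem:gap}
For $0<\gamma\leq1/2$ there is $N\leq\gamma^{-O(1)}$ with the following property. Let $h\geq1$ bound $h(\lambda)$ and $h(\lambda')$, and assume $\hhat(P)+\hhat(P')\leq h/N$. Let $T$ be a finite set of places at which $P$ and $P'$ are $\eta_v$-congruent, with $\gamma h<\sum_Tn_v\eta_v\leq h$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Both points are torsion of order at most $N$.
\item[(ii)] There are an isogeny $\phi$ and an integer $1\leq a\leq N$ with $\phi(P)=aP'$. The places of $T$ at which $\phi$ does not agree with $a$ satisfy $\sum n_v\eta_v\leq\gamma h$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define functions $\varphi_v$ on $(E\times E')^{\mathrm{an}}_v$, with $\varphi_v=0$ for $v\notin T$. Let $\mu_v$ be the canonical probability measure.

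In case (a), put $\nu=\max\{|x|,|\lambda|\}\max\{1,|x'|\}$ and
\[
\varphi_v=\log\max\{\nu,|x-x'|\}-\log\max\{e^{-\eta_v}\nu,|x-x'|\}.
\]
On the support of $\mu_v$ we have $|\lambda|\leq|x|,|x'|\leq1$ and $|x-x'|=\max\{|x|,|x'|\}$, so $\varphi_v$ vanishes there. Now consider any multiple of the section over the disc. Its $x$-coordinate stays in one component of the complement in $\IP^{1,\mathrm{an}}$ of the segment joining the Gauss points of radii $|\lambda|$ and $1$. The Schwarz lemma gives $|x-x'|\leq e^{-\eta_v}\nu$ at $(nP,nP')$, so $\varphi_v=\eta_v$ at these points.

In case (b), put $\varphi_v=\max\{0,\eta_v-|\xi-\xi'|\}$. By \eqref{eq:xi}, its mean is at most $\eta_v/4$, and $\varphi_v(nP,nP')\geq\eta_v/2$ for $0\leq n\leq N$. Altogether,
\begin{equation}\label{eq:bias}
\sum_vn_v\Bigl(\varphi_v(nP,nP')-\int\varphi_v\,d\mu_v\Bigr)\geq\frac{\gamma h}4\qquad(0\leq n\leq N).
\end{equation}

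Each $\varphi_v$ is a difference of two semipositive metrics on the pullback of $\cO(2,2)$ by $(x,x')$. Hence $(\varphi_v)$ is a difference of two nef adelic line bundles, and all intersection numbers formed from these and $\Lbar$ are $O(h)$. Yuan's inequality \cite[Theorem 2.2]{Yuan} states that $\widehat{\mathrm{vol}}(\overline A-\overline B)\geq\overline A^3-3\overline A^2\overline B$ for nef $\overline A,\overline B$. As $\Lbar^3=0$, it yields for small $\delta>0$ and some large $m$ a section $F\neq0$ of $L^{\otimes m}$ with
\[
\log\|F\|_v\leq m(b_v-\delta\varphi_v),\qquad\sum n_vb_v=\delta\sum n_v\int\varphi_v\,d\mu_v+O(\delta^2h).
\]
We take $\delta=c\gamma$ with $c$ small.

Let $\tau$ be the multiplicity of $F$ at $(nP,nP')$. We apply Cauchy's estimate on balls of radii $r_v$ in the Lie algebra. The radii are chosen so that $\varphi_v$ and the logarithmic norm of a local frame of $L$ vary by at most $\delta^2$ at infinite places and are constant at finite places. By the explicit formulas, this is possible with $\sum n_v\log(1/r_v)=O(h+\log(1/\gamma))$. The product formula for a non-zero Taylor coefficient of order $\tau$ and \eqref{eq:bias} give
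\[
c\gamma^2h\leq n^2h/N+O\bigl((h+\log(1/\gamma))\,\tau/m\bigr).
\]
Thus $\tau\geq c\gamma^3m$ for $0\leq n\leq N^{1/3}$.

Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Phil} provides a proper abelian subvariety $B\subset E\times E'$ such that the product of $\deg B$ and the number of classes modulo $B$ of the points $(nP,nP')$, $0\leq n\leq N^{1/3}/2$, is $O(\gamma^{-6})$. So $(aP,aP')\in B$ for some positive $a=O(\gamma^{-6})$. Hence, with $N_0\leq\gamma^{-O(1)}$ independent of $N$, either one of the two points has order at most $N_0$, or $\phi(P)=aP'$ with $a,\deg\phi\leq N_0$.

To conclude, we use a consequence of \eqref{eq:HS}. Let $b\leq N_0^{O(1)}$ and let $M$ be a large power of $N_0/\gamma$. Suppose that $G_v(kbP)\geq c\eta_v$ for $1\leq k\leq M$ on a set of places with $\sum n_v\eta_v\geq\gamma h/N_0^{O(1)}$. Then $bP$ has order at most $M$. Indeed, otherwise
\[
M^3b^2h/N\geq M\gamma h/N_0^{O(1)}-O(h+\log M),
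\]
which is false for large $N$.

If $bP'=0$, the congruences and \eqref{eq:B2} give this hypothesis on all of $T$, and we obtain (i). The case $bP=0$ is symmetric. Finally, let $\phi(P)=aP'$, and consider a place where $\phi$ does not agree with $a$. In good reduction, $P$ is killed modulo $e^{-\eta_v}$ by the isogeny $\phi-[a]$, hence by its degree. Otherwise, $\phi$ is induced by $u\mapsto u^{a'}$ with $a'\neq a$ and $|a'|\leq N_0$; at infinite places this holds because $Q\geq N$. Then $\phi(P)=aP'$ shows that $(a-a')P$ is congruent to the origin in case (a). In case (b), it shows that $\|(a-a')\beta\|=O(N_0/N)$. So the hypothesis holds at $v$ for some $b\leq N_0^{O(1)}$. If such places have $\sum n_v\eta_v>\gamma h$, we choose the most frequent $b$ and obtain (i). If not, (ii) holds.
\end{proof}

\section{A Wronskian identity}\label{sec:wronskian}

Let $\del\neq0$ be a derivation of bounded complexity on $C$. The periods of $dx/2y$ on $E_i$ span the kernel of a monic operator $\cD_i$ in $\del$. Its order is $1$ if $\lambda_i$ is constant and $2$ otherwise. The elliptic logarithm of $\sigma_i$ solves $\cD_il_i=\rho_i$ for a rational function $\rho_i$ \cite{Manin}. The coefficients of $\cD_i$ and the functions $\rho_i$ have bounded complexity. Transversality implies $\rho_i\neq0$.

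\begin{lemma}\label{lem:wronskian}
There are functions $R_{i0},\dots,R_{i7}$ of bounded complexity with the following property. In any differential field extension, let $\cD_il_i=\rho_i$ and $\cD_iB_i=0$. Let $\Theta$ be a sum of products of an element of $\ker\cD_1$ and one of $\ker\cD_2$. Then $\Phi=l_1B_2+l_2B_1+\Theta$ satisfies
\[
B_i=\sum_{k=0}^7R_{ik}\,\del^k\Phi\qquad(i=1,2).
\]
\end{lemma}

\begin{proof}
The pairs $(a,y)$ with $\del a=0$ and $\cD_iy=a\rho_i$ are the solutions of a differential module of rank at most $3$. In the tensor product of the two solution spaces, consider the subspace on which $a\otimes a$ vanishes. It is the solution space of a module of rank at most $8$. This module contains $\Phi=y\otimes y$, $B_1=y\otimes a$, and $B_2=a\otimes y$.

If $\Phi$ vanishes for a complex solution, then so do $B_1$ and $B_2$, because the algebraic monodromy group translates $l_1$ and $l_2$ independently by arbitrary periods. Therefore $B_1$ and $B_2$ lie in the submodule generated by $\Phi$. Cramer's rule bounds the complexity of the coefficients.
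\end{proof}

\section{Curves of bounded height}\label{sec:smallh}

In this section, we prove Proposition \ref{prop:curve} when $h\leq D^{\kappa_0}$, for any given $\kappa_0$. By \cite[Th\'eor\`eme 1.4]{DP} and Masser's matrix lemma, a curve of degree at most $D$ in a principally polarized abelian surface of height at most $h$ has essential minimum at least $(Dh)^{-O(1)}$, unless it is a translate of an elliptic curve. With \eqref{eq:fund}, this settles the case where both $\lambda_i$ are constant. By symmetry, we may assume that $\lambda_1$ is not constant. We take $\del=d/d\lambda_1$.

\subsection*{A torsion value and a prime}
Fix a plane equation $F(\lambda_1,\theta)=0$ for $C$ of bounded complexity. Let $\mathcal F$ consist of the non-zero functions among $\lambda_i$, $\lambda_i-1$, $\del\lambda_2$, $\theta$, $F_\theta$, $\rho_i$, $R_{ik}$, and the coefficients of $\cD_i$. We mark their zeros and poles and the ramification points of $\lambda_1$.

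Ulmer and Urz\'ua \cite{UU} bound the number of points where $\sigma_1$ is tangent to a torsion multisection by twice the genus plus the number of singular fibers. With Lemma \ref{lem:values}, we can thus choose any bounded number of bounded primes $\ell$ such that
\begin{itemize}
\item there is a torsion value $s_\ell$ of order $\ell$ for which $\lambda_1(s_\ell)$ is not the value of $\lambda_1$ at a marked point;
\item no point of tangency has order $\ell$, or $\ell p$ with a prime $p>\ell$.
\end{itemize}

Consider the values of $\mathcal F$ at the $s_\ell$, the differences between $\lambda_1(s_\ell)$ and the finite marked values, and the non-zero coefficients of $F$. The sum of their heights is bounded. Call a place \emph{good} if $\bigl|\log|\alpha|_v\bigr|\leq p^{-1/2}$ for all these numbers $\alpha$, where $v\mid p$. If $p_0$ is a large power of $D$, then for most primes $p\in[p_0,2p_0]$ the good places above $p$ satisfy $\sum n_v\geq1/2$.

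We will apply Lemma \ref{lem:gap} with $N\leq p_0^{O(1)}$. An integer up to $N$ has $O(1)$ prime factors in $[p_0,2p_0]$. So we can also require that $p$ does not divide the order of any $\sigma_2(s_\ell)$ that is torsion of order at most $N$.

Let $v\mid p$. At each point of the skeleton of $C$, consider the order of $\sigma_1$ modulo the kernel of reduction. Each vertex and each open edge gives rise to at most one prime order. Indeed, on an edge with good reduction, the reduction of $\sigma_1$ is constant. On an edge with multiplicative reduction, $u_1^\ell/q_1^b$ is a unit on the annulus, so it is congruent to $1$ on the whole edge or nowhere on it.

As we have many more primes $\ell$ than vertices and edges, we can fix $\ell$ and a set $T_0$ of good places, with $\sum_{T_0}n_v\geq1/4$, at which the order $\ell$ does not occur on the skeleton. Put $s_0=s_\ell$.

\subsection*{The disc}
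For $v\in T_0$, let $U$ be the maximal open disc around $s_0$ without marked points, with coordinate $|t|<1$ centered at $s_0$. We put
\[
r=p^{-p^{-3/2}}
\]
and write $|\cdot|_r$ for the Gauss norm of radius $r$. In this section, $\ll$ and $\asymp$ involve absolute constants.

By the implicit function theorem, $U$ contains a disc of radius $1/2$ in the coordinate $\lambda_1$. The functions in $\mathcal F$ and $d\lambda_1/dt$ have no zeros on $U$, so their absolute values are constant and $\asymp1$. In particular, $|\del f|_r\ll|f|_r$ for meromorphic $f$. Passing to adapted coordinates multiplies logarithms and periods by a unit of size $\asymp1$, which we suppress.

The section $\ell\sigma_1$ lies in the formal group on $U$. Let $z\in t\cO[[t]]$ be its parameter $-x/y$. By the choice of $\ell$, we have $\sup_U|z|=1$. The number $e$ of zeros of $z$ is bounded independently of $p$, so $|z|_r^p\geq r^{ep}\gg1$.

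Write the invariant differential as $\sum a_mz^{m-1}dz$ with $a_m\in\IZ[\lambda_1]$. Then
\[
l_1=\frac1\ell\sum_{m\geq1}\frac{a_m}mz^m
\]
solves $\cD_1l_1=\rho_1$. The polynomial $B_1=a_p$ reduces to the Hasse invariant, and the Cartier operator gives $a_{mp}\equiv a_pa_m^p$ modulo $p$. By Igusa \cite{Igusa}, the Hasse invariant has simple roots and solves the Legendre equation modulo $p$. Consequently,
\begin{equation}\label{eq:Hasse}
\max\{|B_1(s_0)|,|\del B_1(s_0)|\}\asymp|B_1|_r\asymp1,\qquad|\cD_1B_1|_r\ll p^{-1}.
\end{equation}
Moreover, $\chi=pl_1/B_1$ differs from $\ell^{-1}\sum_{m<p}(a_mz^m)^p/m$ by $O(p^{-1})$ in the norm $|\cdot|_r$. Hence
\begin{equation}\label{eq:chi}
|\chi|_r\asymp1,\qquad|\del\chi|_r\ll p^{-1}.
\end{equation}

\subsection*{Common zeros}
Points of order at least $p^2$ in the formal group have absolute value at least $p^{-1/p(p-1)}>r$. So the zeros of $l_1$ in $|t|\leq r$ are torsion values of order $\ell$ or $\ell p$, and they are simple. For each such zero $s$, the points $\sigma_2(s_0)$ and $\sigma_2(s)$ are $\log(1/r)$-congruent at $v$.

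There are boundedly many torsion values $s$ of these orders. For each, we apply Lemma \ref{lem:gap} to the places of $T_0$ at which $s$ lies in the disc $|t|\leq r$, with $\gamma$ a large negative power of $p_0$. This is allowed by \eqref{eq:small}. We discard the exceptional places in (ii), and all these places if their weight is too small for the lemma to apply. Some $v\in T_0$ survives, and we fix it.

We claim that there is an analytic function $y$ on $U$ that vanishes at all zeros of $l_1$ in $|t|\leq r$, with $|y|_r\ll p$. In addition, either $\cD_2y=\rho_2$, or $\cD_2y=0$ and $y=t+O(t^2)$. There are three cases.
\begin{itemize}
\item The point $\sigma_2(s_0)$ has order $n\leq N$. Then all $\sigma_2(s)$ are torsion, and we take $y=n^{-1}\log(n\sigma_2)$. Recall that $p\nmid n$.
\item Otherwise, (ii) holds for all $s$. If $\lambda_2$ is constant, then $\phi=[a]$ and $\sigma_2(s)-\sigma_2(s_0)$ is torsion. We take $y=\log(\sigma_2-\sigma_2(s_0))$.
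\item If $\lambda_2$ is not constant, we take the solution $y=t+O(t^2)$ of $\cD_2y=0$. In good reduction, parallel transport on $U$ converges and is given by the comparison with crystalline cohomology \cite{BO}. Between $s_0$ and $s$ it is thus induced by $\phi/a$ and preserves the Hodge filtration. This means $y(s)=0$. In multiplicative reduction, $y$ is a unit times $\log(q_2/q_2(s_0))$, and $q_2(s)^a=q_2(s_0)^a$.
\end{itemize}
In all cases, the $m$-th Taylor coefficient of $y$ is $\ll\max_{k\leq m}|k|_v^{-1}$. This is clear for logarithms. For a second-order equation with convergent solutions and nowhere vanishing Wronskian, it is the theorem of Dwork and Robba \cite{DR}. It implies $|y|_r\ll p$, and the claim follows.

\subsection*{The contradiction}
The function
\[
B_2=B_1y/l_1=py/\chi
\]
has no poles in $|t|\leq r$. By \eqref{eq:chi} and $|\cD_2(py)|_r\ll p^{-1}$, it satisfies $|B_2|_r\ll1$ and $|\cD_2B_2|_r\ll p^{-1}$.

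Let $\widetilde B_i$ be the formal solution of $\cD_i\widetilde B_i=0$ with the same initial values at $s_0$ as $B_i$. Up to any fixed order, the Taylor coefficients of $\widetilde B_i-B_i$ are $O(p^{-1})$. As $l_1B_2-yB_1=0$, the same holds for $\Phi=l_1\widetilde B_2-y\widetilde B_1$. By Lemma \ref{lem:wronskian}, it holds for $\widetilde B_2$, and thus for $yB_1=l_1B_2$.

On the other hand, $y$ has a Taylor coefficient of order at most $2$ and size $\gg1$. By \eqref{eq:Hasse}, $B_1$ has one of order at most $1$. So $yB_1$ has one of order at most $3$. This gives $1\ll p^{-1}$, a contradiction.

\section{Curves of large height}\label{sec:largeh}

We now prove Proposition \ref{prop:curve} for $h\geq D^{\kappa_0}$, with $\kappa_0$ large. No implied constant in this section depends on $\kappa_0$.

By the Hodge index theorem, $(-(\overline A-\overline B)^2)^{1/2}$ is a pseudo-distance between adelic $\IR$-line bundles of degree one on $C$. Let $X_i\subset\cE$ be the two projections of $X$. We apply the triangle inequality to the normalizations of $\Lbar_1$, $\Lbar_2$ and of the two pullbacks of $\overline{\cO}(1)$. With Lemma \ref{lem:values}, this gives
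\[
h(X)\leq D^{O(1)}\bigl(1+H(X)+h(X_1)+h(X_2)\bigr).
\]
By symmetry, we may assume $h(X_1)\geq D^{-O(1)}h$.

\subsection*{Long annuli}
We mark the zeros and poles of $\lambda_i$, $\lambda_i-1$, $x_i$, and $x_i-1$. For each of the three coordinate pairs $(\lambda,x)$ on $E_1$, put $\Log=(\log|\lambda|_v,\log|x|_v)$. We define a finite set $\mathcal V_v\subset\IR^2$ as the union, over the three pairs, of the following sets.
\begin{itemize}
\item For finite $v$, take the vertices of the tropical curve $\Log(C^{\mathrm{an}}_v)$.
\item For infinite $v$, take the points $(\log|\alpha|,\log|\alpha'|)$, where $\alpha$ and $\alpha'$ are non-zero finite critical values of $\lambda$ and $x$. Values at marked points count as critical.
\end{itemize}
These sets have bounded cardinality. If $R_v$ is the largest norm of an element of $\mathcal V_v$, then $\sum n_vR_v\leq D^{O(1)}h$.

Let $M$ be a large power of $D$. By Lemmas \ref{lem:values} and \ref{lem:interpol}, for most primes $\ell\in[M,2M]$ there is a torsion value $s_\ell$ of order $\ell$ with $h(\lambda_1(s_\ell))\geq h'$. Here $h'=D^{-O(1)}h$ does not depend on $M$. Let $Q_v$ and $\beta_v$ be the invariants of $\sigma_1(s_\ell)$. Since $\sum n_vG_v=0$, inequality \eqref{eq:B2} shows that the places with $\|\beta_v\|>1/10$ satisfy $\sum n_vQ_v\geq ch'$.

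We discard the places that lie above $\infty$ or above a prime $p\leq M'$ and have $Q_v\leq M'$. Here $M'$ is a power of $D$ that is large in terms of all other bounded quantities in this section. We lose at most $M'^2$, which is negligible for large $\kappa_0$. From now on, this allows us to absorb bounded errors at infinite places and at small primes.

Suppose that $\Log(s_\ell)$, in adapted coordinates, is within $Q_v/M^4$ of $\mathcal V_v$. Then $Q_v=O(R_v)$. By \eqref{eq:xi}, $\|\beta_v\|$ is within $O(M^{-4})$ of one of boundedly many numbers that depend only on $v$. As $\beta_v$ has denominator $\ell$, this happens for at most $D^{O(1)}$ primes $\ell$, independently of $M$. Averaging over $\ell$, we find a prime $\ell$ for which the other places still satisfy $\sum n_vQ_v\geq ch'$.

At each of these places, there is an annulus in $C^{\mathrm{an}}_v$ with the following properties. It has modulus at least $D^{-O(1)}Q_v$ and no marked points. One of $\lambda,x$ has non-zero winding number on it, and $\Log$ stays within $Q_v/M^3$ of $\Log(s_\ell)$. For finite $v$, this holds because a segment of the tropical curve through $\Log(s_\ell)$ is covered by boundedly many edges of the skeleton. For infinite $v$, one of $\lambda,x$ is unramified over a long annulus around its value at $s_\ell$, and we take the component of the preimage through $s_\ell$.

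On the inner part of an annulus, a function of degree $O(D)$ without zeros or poles is a monomial up to an exponentially small relative error. At infinite places, this follows from the Laurent expansion of its logarithmic derivative, which is $O(D)$ by the distortion theorem for multivalent functions \cite{Hayman}. By \eqref{eq:xi}, the same holds for $q_i$ and $u_i$ wherever $Q_i$ is large.

After shrinking, we thus have a set $T$ of places and annuli $\cA_v=\{|\log|t||\leq\eta_v\}$ such that
\begin{equation}\label{eq:weight}
\sum_{v\in T}n_v\eta_v\geq D^{-O(1)}h .
\end{equation}
On $\cA_v$, the functions $q_1$ and $u_1$ are constant multiples of $t^m$ and $t^{m'}$ up to factors $1+O(e^{-\eta_v})$, and
\begin{equation}\label{eq:annulus}
\eta_v\leq Q_1\leq D^{O(1)}\eta_v,\qquad\|\beta_1\|\geq\frac1{20},\qquad|m'-\beta_1m|\geq\frac1{3M}.
\end{equation}
The last inequality holds because $(m,m')\neq0$ has size $O(D)$ and $\beta_1$ is within $O(M^{-3})$ of a fraction with denominator $\ell$.

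\subsection*{Degeneration of the second factor}
Let $\gamma$ be a large negative power of $D$, and let $T'\subseteq T$ consist of the places where $\log^+|j_2|\leq\gamma\eta_v$ on $\cA_v$. For $v\in T'$, the function $\log^+|x_2|$ is affine in $\log|t|$, up to $O_v(1)$, on one half of $\cA_v$. Let $\psi_v$ be the tent function in $\log|t|$ with slopes $\pm1$ that is supported on this half.

The integral $\int\psi_v\,c_1(\Lbar_i)$ is a second difference of circle means of $G_v(\sigma_i)$. For $i=2$, it is $O(\gamma\eta_v)$. For $i=1$, it is at least $D^{-O(1)}\eta_v$ by \eqref{eq:annulus}, since the second derivative of $\frac12\mathbf B_2(\beta_1)Q_1$ in $\log|t|$ is $(m'-\beta_1m)^2/Q_1$. The Dirichlet energy of $\psi_v$ is $O(\eta_v)$. The Hodge index theorem for $(\psi_v)$ and $\Lbar_1/\deg L_1-\Lbar_2/\deg L_2$ therefore gives
\[
\sum_{v\in T'}n_v\eta_v\leq D^{O(1)}H(X).
\]
So we can remove $T'$. At the other places, we pass to a subannulus on which $|j_2|$ is large. Keeping \eqref{eq:weight} and \eqref{eq:annulus}, we may now assume that $Q_2\geq c_0\eta_v$ and $|Z_2|\leq Q_2$ on $\cA_v$. Moreover, $q_2$ and $u_2$ are monomials up to factors $1+O(e^{-\eta_v})$.

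\subsection*{Common zeros}
By \eqref{eq:annulus}, the values of $\beta_1$ on the middle half of $\cA_v$ fill an interval of length at least $D^{-O(1)}$. So there is a bounded $n_0$ such that, for each $n\geq n_0$, the interval contains a fraction $b/n$. The function $w=u_1^n/q_1^b$ has winding number $k=nm'-bm$, and $|k|\geq n/3M$. For bounded $n$, the equation $w=1$ has $|k|$ distinct solutions in the middle half. They are torsion values of order dividing $n$. They lie on a circle, up to an exponentially small error if $v\mid\infty$.

Fix such a torsion value $s_v$ for $n=n_0$, avoiding the poles of the $R_{ik}$ below. Then take for $n$ a much larger power of $D$, and call the solutions of $w=1$ the \emph{cluster} at $v$. For any $s,s'$ in the cluster, $\sigma_2(s)$ and $\sigma_2(s')$ are $\eta_v$-congruent in the sense of (b). We apply Lemma \ref{lem:gap} to each of the boundedly many pairs of torsion values of order dividing $n$, and discard places as in Section \ref{sec:smallh}. If the parameter in the lemma is a sufficiently large negative power of $D$, then \eqref{eq:weight} persists with half its right-hand side.

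At each remaining place, there is a function $f=u_2^{a_1}q_2^{-a_2}$, with bounded integers $a_1\neq0$ and $a_2$, such that $f(s)/f(s')$ is a root of unity of bounded order for all $s,s'$ in the cluster. Indeed, if one $\sigma_2(s)$ is torsion of order at most $N$, then all are torsion of bounded order. They then share the same rational value $\beta_2=a_2/a_1$. Otherwise, (ii) holds for all pairs. It gives $u_2(s)^a=u_2(s')^a$, and we take $f=u_2$.

Let $k'$ be the winding number of $f$. Then $f^kw^{-k'}$ has winding number zero and is nearly constant. On the cluster, its values differ by roots of unity of bounded order. By the choice of $M'$, they are all equal to one number $\alpha$. So $f^kw^{-k'}/\alpha-1$ has absolute value at most $1$ on $\cA_v$ and has $|k|$ zeros in the middle half. The Green function of $\cA_v$ is at least $c\eta_v$ between points of the middle half. Jensen's formula therefore gives
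\begin{equation}\label{eq:Jensen}
\log|f^kw^{-k'}/\alpha-1|\leq-c|k|\eta_v
\end{equation}
on the middle half.

\subsection*{The contradiction}
Let $\theta$ be one of the adapted coordinates $\lambda,x$ of $E_1$ with non-zero winding number, and let $\del=\theta\,d/d\theta$. There are at most six such derivations, and we fix the $R_{ik}$ for all of them. Define $\omega_i\in\ker\cD_i$ by $dx/2y=\omega_i\,du/u$. Then $\omega_i\log q_i\in\ker\cD_i$ and $\cD_i(\omega_i\log u_i)=\rho_i$. Lemma \ref{lem:wronskian} applies to the formal expansion at $s_v$ of
\[
\Phi=\omega_1\omega_2\log\frac{f^kw^{-k'}}{(f^kw^{-k'})(s_v)},
\]
with $B_1=ka_1\omega_1$.

The $\omega_i$ and their first derivatives up to order $7$ are bounded, and $\log|\omega_1|\geq-O(Q_1)$. By \eqref{eq:Jensen} and Cauchy's estimate, the derivatives of $\Phi$ at $s_v$ of order at most $7$ have absolute value at most $e^{-c|k|\eta_v}$. We infer that
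\[
\max_{0\leq i\leq7}\log|R_{1i}(s_v)|_v\geq cn\eta_v/M .
\]
We sum over $v$. By \eqref{eq:weight}, the right-hand side contributes at least $nD^{-O(1)}h$. The left-hand side contributes at most the sum of the heights of the $R_{1i}$ at the torsion values of order dividing $n_0$, which is at most $D^{O(1)}h$. Neither exponent depends on $n$. This is a contradiction for large $n$, and Proposition \ref{prop:curve} is proved.

\section{Reductions in higher dimension}\label{sec:reductions}

We call a transverse $X\subset\cE^g$ \emph{reduced} if $d=\dim X=g-1$ and the Betti map of any $d$ of the sections $\sigma_k$ has generic rank $d$. A pair $(j,g)$ with $j<g$ is \emph{independent} if, for every elliptic subscheme $E'\subset E_j\times E_g$, the Betti map of $\sigma$ in $A/E'$ has generic rank $d$. Here and below, subschemes may be defined over a finite cover.

A reduced $X$ has an independent pair. Otherwise, the image of the differential of the Betti map, which is a hyperplane in $\Lie A$, contains $\Lie E_j'$ for some $E_j'\subset E_j\times E_g$ and every $j<g$. As $E'_j\neq E_g$, the hyperplane equals $\sum\Lie E_j'$. Then $\sigma$ is flat modulo $\sum E_j'$, contrary to transversality.

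Let $\omega_k$ denote any complex linear combination of local periods of $E_k$. Let $l_k$ denote the sum of a logarithm of $\sigma_k$ and any such combination. Near a point $x\in X(\IC)$, we consider the following systems of $d$ equations:
\begin{enumerate}
\item[(I)] $l_k=0$ for all but one index $k$;
\item[(II)] $l_k=0$ for $k\neq j,g$, and $l_j\omega_g+l_g\omega_j=0$, where $(j,g)$ is independent and $(\omega_j(x),\omega_g(x))\neq0$.
\end{enumerate}

\begin{lemma}\label{lem:Z}
If $X$ is reduced, there is a proper closed subset $\cZ\subset X$ of bounded degree such that no point outside $\cZ$ is a non-isolated solution of one of these systems.
\end{lemma}

\begin{proof}
Outside a hypersurface of bounded degree, $X$ has \'etale coordinates in which the $l_k$ and $\omega_k$ satisfy an integrable linear system with rational coefficients of bounded degree. By Gabrielov and Khovanskii \cite{GK}, the multiplicity of an isolated common zero of Noetherian functions is polynomial in the degrees when the numbers of variables and functions are fixed. So isolated solutions have multiplicity at most a bounded $\nu$.

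Having multiplicity greater than $\nu$ is a determinantal condition on the jets of order $\nu$. It thus has bounded degree in $x$ and the initial values. Eliminating the initial values, we obtain a constructible subset of $X$ whose closure has bounded degree. It remains to show that it omits a very general point $x$.

Suppose that a system has a curve germ $\Gamma$ of solutions through $x$, and let $F\subseteq X$ be its Zariski closure. Let $W$ be the smallest weakly special subvariety containing $F$. Over its base, $W$ is a translate of an abelian subscheme $B$ by a section with constant Betti coordinates \cite[Section 5]{GaoBetti}. As $x$ is very general, $B$ comes from a subscheme of $A$, and the Betti maps of all quotients of $A$ have their generic rank at $x$.

In the uniformizing coordinates $(\tau_k,z_k)$, the equations are algebraic, and they are affine in $z$. Their linear parts at $x$ have a line $\Lambda$ as common kernel. Let $\varrho$ be their rank on $\Lie B$. Gao's Ax--Schanuel theorem \cite[Theorem 1.1]{GaoAS} states that the dimensions of $F$ and of the Zariski closure of a lift of $\Gamma$ add up to at least $\dim W+1$. The second dimension is at most $\dim W-\varrho$, so $\dim F\geq\varrho+1$.

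The Betti map of $A/B$ is constant on $F$, so its rank is at most $d-\varrho-1$. If $\varrho=\dim B$, then the Betti map of $A$ has rank less than $d$, which is false. Otherwise, $\varrho=\dim B-1$ and $\Lambda\subseteq\Lie B$. Then the Betti map of $A/B$ has rank less than $\dim A/B$. But $B$ contains a factor $E_k$ in case (I), and an elliptic subscheme of $E_j\times E_g$ in case (II). This contradicts the assumptions.
\end{proof}

\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem \ref{thm:main} for reduced $X$.
\end{lemma}

\begin{proof}
Choose a minimal set of indices for which the Betti map is not generically submersive, and project to these factors. This preserves transversality, keeps the degree bounded, and does not increase $\muhat$. The Betti map now has generic rank $d=g-1\geq1$, and so does that of any $d$ sections. However, $\dim X$ may exceed $d$.

Let $X'$ be a general linear section of dimension $d$. It is transverse by the Lefschetz theorem for fundamental groups, and we can choose it reduced. We show that $\muhat(X')\leq\muhat(X)$.

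By Gao's criterion \cite[Theorem 1.1]{GaoBetti}, a Betti rank less than $g$ means that there is an abelian subscheme $B$ with $\dim X_B<g-\dim B$. Here $X_B$ is the image of $X$ under the modular map of $A/B$ to the universal family. Write $\hhat=\hhat_B+\hhat_{B^\perp}$ according to the orthogonal decomposition of $A$. The second summand factors through $X_B$.

The Betti map of $X'$ is generically immersive. So $X'\to X_B$ is dominant, with general fibers of dimension $\dim B$. On a component of a general fiber, which is not contained in $\cZ$, the Betti map of the $B$-component of $\sigma$ is generically a local diffeomorphism. The points with $\hhat_B=0$ are therefore Zariski-dense in it. Hence $\muhat(X')$ is at most the essential minimum of $\hhat_{B^\perp}$ on $X_B$, and this is at most $\muhat(X)$.
\end{proof}

\section{Completion of the proofs}\label{sec:last}

\begin{proof}[Proof of Theorem \ref{thm:main}]
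Let $X$ be reduced and $h=\max\{1,h(X)\}$. We enlarge $\cZ$ by the hypersurface of Lemma \ref{lem:interpol}.

First, we find a point $x\notin\cZ$ at which $\sigma_1,\dots,\sigma_d$ have bounded order. Suppose that $V\not\subseteq\cZ$ has dimension $d-k$ and bounded degree, and that $\sigma_1,\dots,\sigma_k$ have bounded order on $V$. Then $\sigma_{k+1}$ is not flat on $V$, since otherwise a system (I) would have non-isolated solutions at all points of $V$. By Lemma \ref{lem:values}, we obtain distinct divisors of $V$ on which $\sigma_{k+1}$ has order $\ell$, for all but boundedly many primes $\ell$. For some bounded $\ell$, such a divisor is not contained in $\cZ$. After $d$ steps, we arrive at $x$.

For $j<g$, let $C_j$ be a component through $x$ of the locus on which the $\sigma_k$ with $k\neq j,g$ have the same orders as at $x$. By (I), it is a curve on which neither $\sigma_j$ nor $\sigma_g$ is flat. Let $C_j'\subset\cE^2$ be its projection to the factors $j$ and $g$.

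If $C_j'$ is not transverse, then $E_j$ and $E_g$ are isogenous along $C_j$. The relation between $\sigma_j$ and $\sigma_g$ reads $l_j/\omega_j+l_g/\omega_g=0$ for suitable periods, so $(j,g)$ is not independent by (II). Furthermore, there is an isogeny of bounded degree. Indeed, $C_j'$ either dominates a modular curve or is a translate of an elliptic curve in one fiber, and that curve has bounded degree.

We claim that some $C_j'$ is transverse and satisfies $\max\{1,h(C_j')\}\geq D^{-O(1)}h$. If $h$ is bounded, any independent pair will do. Otherwise, Lemma \ref{lem:interpol} shows that some coordinate $x_i\in\cE$ of $x$ has height at least $D^{-O(1)}h$.
\begin{itemize}
\item If $i<g$ and $C_i'$ is transverse, take $j=i$.
\item If $i=g$, take any independent pair.
\item If $i<g$ and $C_i'$ is not transverse, then $h(\lambda_i(x))\geq D^{-O(1)}h$, because $x_i$ is torsion. By the isogeny of bounded degree, the same holds for $h(\lambda_g(x))$. Again take any independent pair.
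\end{itemize}
In each case, $C_j'$ contains a point of height at least $D^{-O(1)}h$ that is cut out by a torsion condition of bounded order. The claim follows from B\'ezout's theorem.

Proposition \ref{prop:curve} now gives $H(C_j)\geq H(C_j')\geq D^{-O(1)}h$. The curve $C_j$ arises from $X$ by $d-1$ successive torsion conditions of bounded order. The intermediate varieties have bounded degree and height at most $D^{O(1)}h$. Applying Lemma \ref{lem:slice} at each step, we get $H(X)\geq D^{-O(1)}h$. As $0<L^d\cdot X=O(D)$, the theorem follows from \eqref{eq:fund}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Put $h=\max\{1,h(X)\}$ and let $s\in X(\IQbar)$ satisfy $\hhat(s)\leq h$. We first bound $h(\lambda_i(s))$. By Lemma \ref{lem:values}, for some bounded $m$ the degree of $x(m\sigma_i)$ exceeds that of $\lambda_i$ by any prescribed constant factor. Habegger's quasi-equivalence of heights \cite{Habegger} implies that non-constant functions $f,f'$ of bounded complexity satisfy
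\[
\frac{h(f(s))}{\deg f}\geq\frac{h(f'(s))}{2\deg f'}-D^{O(1)}h .
\]
Since $h(x(m\sigma_i(s)))\leq2m^2\hhat(s)+O(1+h(\lambda_i(s)))$, we deduce $h(\lambda_i(s))\leq D^{O(1)}h$. For constant $\lambda_i$, this is trivial.

Let $F=0$ be the irreducible plane curve parametrized by $(x(n\sigma_1),x(n\sigma_2))$. Let $\Delta$ be its degree and $e$ the degree of the parametrization, so that $e\Delta=O(n^2D)$. We have $\Lbar_i^2\cdot X=0$ by \eqref{eq:fund} and Lemma \ref{lem:values}. Comparing Weil and canonical metrics, we find
\[
e\,h(F)=2n^4H(X)+O(n^2D^{O(1)}h).
\]
For $n$ a large power of $D$, Proposition \ref{prop:curve} gives $h(F)/\Delta\geq n^2D^{-O(1)}h$. The points with $\hhat(s)\leq h/n^2$ map to points of height at most $h'=D^{O(1)}h$. These exponents do not depend on $n$.

Suppose that there are more than $2\Delta^2$ image points. The forms of degree $2\Delta$ vanishing at them are then the multiples of $F$. By duality, this linear space has height $O(\Delta^3h')$. By the lemmas of Gauss and Gelfond, its height is at least $\binom{\Delta+2}2(h(F)-O(\Delta))$. Hence $h(F)=O(\Delta h')$, which is false for large bounded $n$. So only boundedly many points satisfy $\hhat(s)\leq h/n^2$.
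\end{proof}

\end{document}
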